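\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
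\newtheorem{claim}[theorem]{Claim}

\title[Stable coronas]{Stable coronas determine locally subhomogeneous \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that two separable, locally subhomogeneous \cstar-algebras are stably isomorphic if and only if the coronas of their stabilizations are isomorphic. Neither simplicity nor any regularity property is assumed. We also show that the corona of an arbitrary separable, stable \cstar-algebra determines its asymptotic sequence algebra, its first-order theory, and its Cuntz semigroup.
\end{abstract}

\maketitle

Sakai asked whether simple, separable, non-unital \cstar-algebras with isomorphic coronas have to be isomorphic. The question is recorded in \cite{Ell}, where matroid algebras are treated; see also \cite{FGVV}. Its difficulty is that an isomorphism between coronas need not come from any map between the underlying algebras. The Continuum Hypothesis implies that the Calkin algebra has outer automorphisms (\cite{PW}), and that many other coronas have nontrivial automorphisms (\cite{CF}). For this reason the general rigidity theorems for coronas (\cite{MV}, \cite{Vig}, and most recently \cite{AFT}) assume forcing axioms.

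Call $\cQ(A\otimes\cK)$ the \emph{stable corona} of $A$. It determines $K_*(A)$, by the six-term exact sequence. Farah used Kazhdan's property (T) to go beyond K-theory in ZFC, and proved that $\bbC$ and $\cO_\infty$ have nonisomorphic stable coronas (\cite{Far}). Farah and Szab\'o then showed that the stable corona detects tensorial absorption of each strongly self-absorbing \cstar-algebra. They deduced that it distinguishes the strongly self-absorbing algebras from one another (\cite{FS}). We show that it is a complete invariant on a much larger class.

\begin{theoremi}\label{T.A}
Suppose that $A$ and $B$ are separable, locally subhomogeneous \cstar-algebras. Then $\cQ(A\otimes\cK)\cong\cQ(B\otimes\cK)$ if and only if $A\otimes\cK\cong B\otimes\cK$.
\end{theoremi}

In particular, Sakai's question has a positive answer for stable, approximately subhomogeneous \cstar-algebras. Theorem~\ref{T.A} covers all separable AH and ASH algebras, simple or not, with no restriction on dimension growth. Among them are the examples of Villadsen (\cite{Vil}) and Toms (\cite{Toms}), which are not $\cZ$-stable. By \cite{Toms}, even the simple AH algebras cannot be classified by traces together with continuous, homotopy invariant functors. Our proof uses no classification theorem. It produces the isomorphism directly, in two steps.

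The first step applies to all separable algebras. Write $A_\infty=\ell_\infty(A)/c_0(A)$. Call an injection $g\colon\bbN\to\bbN$ \emph{moderate} if $\sup_j|\log(g(j)/j)|<\infty$, and let it act on sequences by $(g^*a)_j=a_{g(j)}$. The following is proved in \S\ref{S.Lift}.

\begin{theoremi}\label{T.B}
Suppose that $A$ and $B$ are separable, stable \cstar-algebras with isomorphic coronas. For every countable set $\cG$ of moderate maps there is an isomorphism $\beta\colon\cM(A)_\infty\to\cM(B)_\infty$ such that
\begin{enumerate}
\item $\beta[A_\infty]=B_\infty$,
\item $\beta$ is the identity on $\bbC_\infty$, and
\item $\beta\circ g^*=g^*\circ\beta$ for all $g\in\cG$.
\end{enumerate}
\end{theoremi}

The restriction of $\beta$ to the constant sequences is represented by asymptotically multiplicative maps $\psi_j\colon A\to B$. If $j\mapsto2j$ belongs to $\cG$, then $\psi_{2^{s+1}}(a)-\psi_{2^s}(a)\to0$. These differences need not be summable, and by themselves they carry only homotopy information.

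The second step shows that on a locally subhomogeneous algebra the maps $\psi_{2^s}$ nevertheless converge up to unitary equivalence. The idea is to use the exponentially many other coordinates near $2^s$. We cut the algebra into local pieces of exponentially small size and send each piece through its own coordinate. Only neighbouring pieces have to be compared, and $\beta$ respects these comparisons. Reassembling the pieces replaces the uncontrolled errors by summable ones. This is done in \S\ref{S.Atlas} and \S\ref{S.Conv}. Since it places no restriction on the target algebra, it also gives the following.

\begin{theoremi}\label{T.C}
Suppose that $A$ and $B$ are arbitrary separable \cstar-algebras with isomorphic stable coronas.
\begin{enumerate}
\item\label{C1} For every separable, locally subhomogeneous $D$ there is a kernel-preserving bijection between the approximate unitary equivalence classes of $^*$-homomorphisms $D\to A\otimes\cK$ and those of $^*$-homomorphisms $D\to B\otimes\cK$.
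\item\label{C2} The Cuntz semigroups $\Cu(A)$ and $\Cu(B)$ are isomorphic.
\item\label{C3} The algebras $A\otimes\cK$ and $B\otimes\cK$ are elementarily equivalent, and so are their multiplier algebras.
\end{enumerate}
\end{theoremi}

We do not know whether Theorem~\ref{T.A} holds for all separable \cstar-algebras; see \S\ref{S.Concl}.

The use of finite-dimensional representations of a property (T) group in a corona is due to Wassermann (\cite{Was}). The observation that their relative commutant retracts onto a sequence algebra comes from \cite{Far} and \cite{FS}. What is added in \S\ref{S.Lift} is that the representation can be assumed to be fixed by the given isomorphism, and that the kernel of the retraction is then preserved. The passage between scales in \S\ref{S.Conv} is in the spirit of controlled K-theory (\cite{Yu}), although all of our equivalences are unstable.

\section{Terminology, notation, and background}\label{S.Term}

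\subsection{Terminology and notation}
We write $\cM(A)$ for the multiplier algebra of $A$, $\cQ(A)=\cM(A)/A$ for its corona, and $\pi$ for the quotient map. Stable algebras are assumed to be nonzero, and $\bbN=\{1,2,\dots\}$. An algebra $A$ is identified with the constant sequences in $A_\infty$. Maps are applied to matrices entrywise.

Approximate unitary equivalence of maps into $B$ refers to unitaries in $\cM(B)$. Two $^*$-homomorphisms from a separable algebra into $B$ are approximately unitarily equivalent if and only if they are conjugate by a unitary in $\cM(B)_\infty$.

\subsection{Noncommutative cell complexes}
A \cstar-algebra is \emph{subhomogeneous} if the dimensions of its irreducible representations have a finite bound. It is \emph{locally subhomogeneous} if every finite subset is contained, up to an arbitrarily small error, in a subhomogeneous \cstar-subalgebra. The latter property passes to stabilizations and unitizations.

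The \emph{noncommutative cell complexes} form the smallest class that contains the finite-dimensional \cstar-algebras and is closed under the following operation. Given $D'$ in the class, a closed Euclidean unit ball $Z$, and a unital $^*$-homomorphism $\phi\colon D'\to C(\partial Z,M_n)$, form
\begin{equation}\label{Eq.pullback}
D=\{(d,f)\in D'\oplus C(Z,M_n): f|_{\partial Z}=\phi(d)\}.
\end{equation}

\begin{theorem}[{\cite[Theorem B]{ENST}}]\label{T.ENST}
Every finite subset of a unital subhomogeneous \cstar-algebra is contained, up to an arbitrarily small error, in a \cstar-subalgebra that is a noncommutative cell complex.
\end{theorem}

By adding $1$ to the finite set we can ensure that the subalgebra contains the unit.

\subsection{Absorbing extensions}
Let $J$ be separable and stable, and let $\cS$ be separable and unital. A unital embedding $\sigma\colon\cS\to\cQ(J)$ is \emph{purely large} if for every $x\in\pi^{-1}(\sigma[\cS])\setminus J$ the algebra $\overline{xJx^*}$ has a stable \cstar-subalgebra that is full in $J$. A map $\theta\colon\cS\to\cM(J)$ is \emph{weakly nuclear} if $b\theta(\cdot)b^*$ is nuclear for all $b\in J$.

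We write $\sim$ for equivalence by a unitary in $\cQ(J)$, and $\oplus$ for the Cuntz sum. Up to $\sim$, this sum is commutative and does not depend on the pair of Cuntz isometries in $\cQ(J)$ used to define it.

\begin{theorem}[{\cite{EK}, see also \cite[\S1]{Gab1}}]\label{T.EK}
If $\sigma$ is a purely large unital embedding and $\theta\colon\cS\to\cM(J)$ is a unital, weakly nuclear $^*$-homomorphism, then $\sigma\oplus(\pi\circ\theta)\sim\sigma$.
\end{theorem}

\subsection{Kazhdan's property (T)}\label{S.T}
Let $\Gamma=\SL_3(\bbZ)$. By property (T) (see \cite{BHV}) there are a finite $\Sigma\subseteq\Gamma$ and $\kappa>0$ with the following property. If $U$ is a unitary representation of $\Gamma$, $\xi$ is a vector, and $\xi'$ is its projection to the space of invariant vectors, then
\begin{equation}\label{Eq.T}
\|\xi-\xi'\|\le\kappa\max_{\gamma\in\Sigma}\|U_\gamma\xi-\xi\|.
\end{equation}

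Let $\mathsf p_j$ be the $j$-th prime. The group $\Gamma$ acts $2$-transitively on the projective plane over the field with $\mathsf p_j$ elements. Its representation $\rho_j$ on the space $H_j$ of functions with sum zero is therefore irreducible, of dimension $d_j=\mathsf p_j^2+\mathsf p_j$. These representations are pairwise inequivalent. Chebyshev's estimate $\mathsf p_j\asymp j\log(j+1)$ shows that
\begin{equation}\label{Eq.dim}
\sup_j|\log(d_{g(j)}/d_j)|<\infty\quad\text{for every moderate }g.
\end{equation}
Let $H=\bigoplus_jH_j$ and $\rho=\bigoplus_j\rho_j$. Let $e_j$ be the projection to $H_j$, and let $\tr_j$ be the tracial state on $\cB(H_j)$.

\section{Recovering $\cM(A)_\infty$ from the corona}\label{S.Lift}

Throughout this section $A$ and $B$ are separable and stable. Let $J_A=\cK(H)\otimes A$, so that $J_A\cong A$. We view $\cB(H)$ as a subalgebra of $\cM(J_A)$ via $c\mapsto c\otimes1$, and write $\tau_A(c)=\pi(c\otimes1)$.

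\begin{lemma}\label{L.scalars}
Suppose that $\Phi\colon\cQ(J_A)\to\cQ(J_B)$ is an isomorphism and that $\cS$ is a separable, unital \cstar-subalgebra of $\cB(H)$. Then $\Phi\circ\tau_A\sim\tau_B$ as maps on $\cS$.
\end{lemma}

\begin{proof}
Let $c\in\cS$ be positive and nonzero, and fix a rank one projection $q$ with $qcq\ne0$. Since $A$ is stable, $q\otimes1$ is the range of an isometry in $\cM(J_A)$. A scalar multiple $y$ of this isometry satisfies $y^*(c\otimes1)y=1$. Thus $\sigma=\Phi\circ\tau_A$ is a unital embedding, and for every such $c$ some $y\in\cQ(J_B)$ satisfies $y^*\sigma(c)y=1$.

We claim that $\sigma$ is purely large. Given $x\in\pi^{-1}(\sigma[\cS])\setminus J_B$, choose $y\in\cM(J_B)$ such that $y^*x^*xy-1\in J_B$. Some isometry $s\in\cB(H)$ satisfies $\|s^*(y^*x^*xy-1)s\|<1$. Hence there is $z\in\cM(J_B)$ such that $v=xz$ is an isometry. Then $vJ_Bv^*$ is stable, full in $J_B$, and included in $xJ_Bx^*$. This proves the claim.

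The map $c\mapsto c\otimes1$ is weakly nuclear, as one sees by compressing $c$ by finite rank projections. Theorem~\ref{T.EK} gives $\sigma\oplus\tau_B\sim\sigma$. The same argument for $\Phi^{-1}$ gives $(\Phi^{-1}\circ\tau_B)\oplus\tau_A\sim\Phi^{-1}\circ\tau_B$, and applying $\Phi$ we get $\tau_B\oplus\sigma\sim\tau_B$. Therefore $\sigma\sim\tau_B$.
\end{proof}

Define $\iota\colon\ell_\infty(\cM(A))\to\cM(J_A)$ and $E\colon\cM(J_A)\to\ell_\infty(\cM(A))$ by
\[
\iota(a)=\sum_je_j\otimes a_j,\qquad E(x)_j=(\tr_j\otimes\id)(e_jxe_j).
\]
Then $\iota$ is a $^*$-homomorphism whose range commutes with $\rho[\Gamma]$. The map $E$ is unital and completely positive, it is invariant under $\Ad\rho(\gamma)$, and $E(\iota(a)x\iota(a'))=aE(x)a'$. Moreover $\iota[c_0(A)]\subseteq J_A$ and $E[J_A]\subseteq c_0(A)$. So with
\[
R_A=\ell_\infty(\cM(A))/c_0(A)
\]
we obtain maps $\iota\colon R_A\to\cQ(J_A)$ and $E\colon\cQ(J_A)\to R_A$ such that $E\circ\iota=\id$.

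The next lemma describes the kernel of $E$ in terms of the corona and $\rho$ alone. The combination of property (T) with the Powers--St\o rmer inequality is familiar from \cite{Kir}.

\begin{lemma}\label{L.states}
Every state $\omega$ on $\cQ(J_A)$ that is invariant under $\Ad\tau_A(\rho(\gamma))$ for all $\gamma\in\Gamma$ satisfies $\omega=\omega\circ\iota\circ E$.
\end{lemma}

\begin{proof}
First let $\psi$ be an invariant bounded functional on $J_A$. For $a\in A$, the functional $k\mapsto\psi(k\otimes a)$ is given by a trace class operator that commutes with $\rho[\Gamma]$. By Schur's Lemma this operator has the form $\sum_j\lambda_je_j$. Hence $\psi=\psi\circ\iota\circ E$.

Fix $\e>0$ and let $L=\kappa^2/\e$. For a family $x=(x_\gamma)_{\gamma\in\Sigma}$ write
\[
\partial x=\sum_{\gamma\in\Sigma}\bigl(x_\gamma-\rho(\gamma)x_\gamma\rho(\gamma)^*\bigr).
\]
Suppose that $y\in J_A$ is a self-adjoint contraction and $E(y)=0$. We claim that
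\begin{equation}\label{Eq.cob}
y-\partial x\le2\e\quad\text{for some self-adjoint }x_\gamma\in J_A\text{ with }\|x_\gamma\|\le L.
\end{equation}

Let $\psi$ be a positive functional on $J_A$ of norm at most $1$, and put $\delta=\sum_{\gamma\in\Sigma}\|\psi-\psi\circ\Ad\rho(\gamma)\|$. Consider the standard form of $J_A^{**}$, with conjugation $\mathcal J$, and let $\xi$ be the vector in the positive cone that represents $\psi$. The representation $U_\gamma=\rho(\gamma)\mathcal J\rho(\gamma)\mathcal J$ satisfies $\|U_\gamma\xi-\xi\|^2\le\delta$ for $\gamma\in\Sigma$, by the Powers--St\o rmer inequality (\cite{Haa}). With $\xi'$ as in \eqref{Eq.T}, the vector functional of $\xi'$ is invariant, and so it vanishes on $y$ by the first paragraph. Therefore
\[
\psi(y)\le2\|\xi-\xi'\|\le2\kappa\delta^{1/2}\le\e+L\delta.
\]
This says that $\inf_x\psi(y-\partial x)\le\e$, where $x$ ranges over the families allowed in \eqref{Eq.cob}. The functionals $\psi$ form a weak$^*$-compact convex set, and the minimax theorem gives \eqref{Eq.cob}.

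Now suppose that $y\in\cM(J_A)$ is a self-adjoint contraction and $E(y)=0$. Fix an approximate unit $(a_m)$ of $A$ with $a_{m+1}a_m=a_m$, and let $h_m=\sum_{j\le m}e_j\otimes a_m$. Pass to a quasicentral approximate unit in the convex hull of $(h_m)$, and take square roots of successive differences, as in \cite{Arv}. This gives positive elements $f_n\in\iota[c_0(A)]$ such that
\[
\sum_nf_n^2=1\text{ strictly},\qquad y-\sum_nf_nyf_n\in J_A,
\]
and $h_{m(n)}f_n=f_n$ for suitable $m(n)$.

The element $y_n=h_{m(n)}yh_{m(n)}$ belongs to $J_A$ and satisfies $E(y_n)=0$. Choose a family $x^n$ for it as in \eqref{Eq.cob}, and let $x_\gamma=\sum_nf_nx^n_\gamma f_n\in\cM(J_A)$. Since each $f_n$ commutes with $\rho[\Gamma]$,
\[
\sum_nf_nyf_n-\partial x=\sum_nf_n(y_n-\partial x^n)f_n\le2\e.
\]
Hence $\omega(\pi(y))\le2\e$. As $\e$ was arbitrary and the same applies to $-y$, we have $\omega(\pi(y))=0$. Thus $\omega\circ\pi$ vanishes on $\ker E$, which contains $x-\iota(E(x))$ for every $x\in\cM(J_A)$.
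\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.B}]
For $g\in\cG$ choose a partial isometry $v_g\in\cB(H)$ that maps each $H_j$ into $H_{g(j)}$ with rank $\min(d_j,d_{g(j)})$. Let $\cS$ be generated by $\rho[\Gamma]$, all $e_j$, and all $v_g$. By Lemma~\ref{L.scalars} there is an isomorphism $\Phi\colon\cQ(J_A)\to\cQ(J_B)$ such that $\Phi\circ\tau_A=\tau_B$ on $\cS$. We omit $\tau_A$ and $\tau_B$ from now on. Let
\[
\alpha=E\circ\Phi\circ\iota\colon R_A\to R_B,\qquad\alpha'=E\circ\Phi^{-1}\circ\iota\colon R_B\to R_A.
\]

If $\psi$ is a state on $R_B$, then Lemma~\ref{L.states} applies to $\psi\circ E\circ\Phi$. Therefore $E\circ\Phi=\alpha\circ E$, and by symmetry $E\circ\Phi^{-1}=\alpha'\circ E$. It follows that $\alpha'\circ\alpha=E\circ\Phi^{-1}\circ\Phi\circ\iota=\id$, and likewise $\alpha\circ\alpha'=\id$. Both maps are unital and completely positive, so by the Schwarz inequality $\alpha$ is a $^*$-isomorphism.

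Let $1_j\in R_A$ be the class of the characteristic function of $\{j\}$. Since $\iota(1_j)=e_j$, we have $\alpha(1_j)=1_j$. The annihilator of $\{1_j:j\in\bbN\}$ in $R_A$ is $A_\infty$. The quotient of $R_A$ by the ideal generated by this set is $\cM(A)_\infty$. Hence $\alpha[A_\infty]=B_\infty$, and $\alpha$ induces an isomorphism $\beta\colon\cM(A)_\infty\to\cM(B)_\infty$ that satisfies (1).

For $\lambda\in\ell_\infty(\bbC)$ the element $z=\alpha(\lambda)-\lambda$ is central in $R_B$. It annihilates every $1_j$, so $z\in B_\infty$. Since $B$ is stable, there is a sequence $u$ of unitaries in $\cM(B)$ such that $z^*uzu^*=0$. Thus $z=0$, and (2) follows.

It remains to prove (3). For $a\in R_A$ let $z(a)=\Phi(\iota(a))-\iota(\alpha(a))$. Then
\[
E(z(a)^*z(a))=\alpha(a^*a)-\alpha(a)^*\alpha(a)=0.
\]
Fix $g\in\cG$ and write $v=v_g$. The identity $\iota(a)v=v\iota(g^*a)$ holds in both coronas, and $\Phi$ fixes $v$. Consequently
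\begin{equation}\label{Eq.link}
v^*v\,\iota\bigl(g^*\alpha(a)-\alpha(g^*a)\bigr)=v^*v\,z(g^*a)-v^*z(a)v.
\end{equation}
By \eqref{Eq.dim}, $E(v^*v)$ is an invertible scalar sequence, and there is a constant $K$ such that $E(v^*yv)\le Kg^*E(y)$ for all $y\ge0$. By the Schwarz inequality, $E$ annihilates both terms on the right-hand side of \eqref{Eq.link}. Therefore $g^*\alpha(a)=\alpha(g^*a)$.
\end{proof}

An isomorphism with the properties listed in Theorem~\ref{T.B} will be called a \emph{$\cG$-isomorphism}. Its inverse is a $\cG$-isomorphism as well.

\section{Atlases for noncommutative cell complexes}\label{S.Atlas}

Let $v\in M_{m,1}(D)$ be a column. For $x\in D$, the column $vx$ is obtained by multiplying each entry by $x$ on the right. For a scalar matrix $c\in M_m$, we write $c\cdot v$ for the matrix product. For example, the column $e=(e_{11},e_{12},\dots,e_{1n})^t$ of matrix units over $D=M_n$ satisfies
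\begin{equation}\label{Eq.e}
e^*e=1\quad\text{and}\quad ex=x\cdot e\quad\text{for all }x\in M_n.
\end{equation}

\begin{definition}
Let $x=(x_1,\dots,x_r)$ be a tuple of self-adjoint elements in a unital \cstar-algebra $D$. An \emph{atlas} for $x$ consists of disjoint finite sets $I_k$, for $k\ge0$, and a \emph{chart} $(v_\mu,c_\mu)$ for every $\mu\in I_k$. Here $v_\mu\in M_{m_\mu,1}(D)$, and $c_\mu=(c_{\mu,1},\dots,c_{\mu,r})$ is a tuple of self-adjoint matrices in $M_{m_\mu}$. We call $k$ the \emph{level} of $\mu$. The following are required, for some constant $L$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $m_\mu\le L$, $|I_k|\le L^{k+1}$, and $\sum_{\mu\in I_k}v_\mu^*v_\mu=1$.
\item\label{A2} For $\mu\in I_k$ the column $\Delta_{\mu,i}=v_\mu x_i-c_{\mu,i}\cdot v_\mu$ satisfies
\[
\Delta_{\mu,i}^*\Delta_{\mu,i}\le L^24^{-k}v_\mu^*v_\mu.
\]
\item\label{A3} For $\mu\in I_k$, at most $L$ indices $\nu\in I_{k-1}\cup I_k\cup I_{k+1}$ satisfy $v_\mu v_\nu^*\ne0$.
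\item\label{A4} For all $n$ and $K$ there is $N$ with the following property. For every $k$ and every $r$-tuple $c$ of self-adjoint matrices in $M_n$, at most $N$ indices $\mu\in I_k$ admit a nonzero $\xi\in M_{m_\mu,n}$ such that
\[
\|\xi c_i-c_{\mu,i}\xi\|\le K2^{-k}\|\xi\|\quad\text{for all }i.
\]
\end{enumerate}
\end{definition}

Condition \ref{A4} is used only to carry \ref{A3} through the induction below. As in \cite{ENST}, that induction depends on having a collar around the boundary of each cell.

\begin{proposition}\label{P.atlas}
Suppose that $D$ is a noncommutative cell complex, $a_1,\dots,a_{r_0}\in D$ are self-adjoint, and $\e>0$. Then there is a tuple in $D$ that has an atlas and whose first $r_0$ terms are within $\e$ of $a_1,\dots,a_{r_0}$.
\end{proposition}

\begin{proof}
If $D$ is finite-dimensional, use the given tuple. At each level take one chart for every simple summand, as in \eqref{Eq.e}.

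Now suppose that $D$ is as in \eqref{Eq.pullback} and that the assertion holds for $D'$. Write $a_i=(a_i',f_i)$. Choose a tuple $x'=(x'_1,\dots,x'_r)$ in $D'$, with $\|x'_i-a'_i\|<\e$ for $i\le r_0$, and an atlas $(v_\mu,c_\mu)_{\mu\in I'_k}$ for it. For $z\in Z\setminus\{0\}$ let $\phi_z\colon D'\to M_n$ be the representation $d\mapsto\phi(d)(z/|z|)$.

Let $t(z)=(1-|z|)/\delta$, where $0<\delta<1/3$ is so small that $\|f_i(z)-\phi_z(x'_i)\|<\e$ whenever $t(z)\le3$ and $i\le r_0$. Put $f_i=0$ for $i>r_0$. Interpolate linearly between $\phi_z(x_i')$ and $f_i(z)$ on the region $2\le t\le3$. This gives self-adjoint elements $x_i=(x'_i,x_i(\cdot))$ of $D$ such that $\|x_i-a_i\|<\e$ for $i\le r_0$ and
\begin{equation}\label{Eq.collar}
x_i(z)=\phi_z(x'_i)\quad\text{whenever }t(z)\le2.
\end{equation}

Every continuous function on $Z$ that is constant on $\partial Z$ defines a central element of $D$. Let $y_1,\dots,y_p$ be the real and imaginary parts of the matrix entries of all $x_i(\cdot)$, each multiplied by $\min(t,1)$. They vanish on $\partial Z$. We will construct an atlas for the tuple $(x,y)$.

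Let $\chi(u)=\cos(\pi u/2)$ for $|u|\le1$ and $\chi(u)=0$ otherwise. For $\lambda\in2^{-k}\bbZ^p$ let
\[
g_{k,\lambda}=\prod_{l\le p}\chi\bigl(2^k(y_l-\lambda_l)\bigr).
\]
Then $\sum_\lambda g_{k,\lambda}^2=1$, only $O(2^{pk})$ of these functions are nonzero, and $|y_l-\lambda_l|<2^{-k}$ wherever $g_{k,\lambda}\ne0$. Also fix continuous $h_0,h_1\colon Z\to[0,1]$ such that $h_0^2+h_1^2=1$, $h_0=1$ on $\{t\le1\}$, and $h_0=0$ on $\{t\ge2\}$. There are two kinds of charts at level $k$.
\begin{itemize}
\item For $\mu\in I'_k$ and $g_{k,\lambda}\ne0$, the \emph{collar chart} $(\mu,\lambda)$ has the column
\[
g_{k,\lambda}\bigl(v_\mu,\ z\mapsto h_0(z)\phi_z(v_\mu)\bigr).
\]
Its matrices are $c_{\mu,i}$ for $x_i$ and the scalar $\lambda_l$ for $y_l$.
\item If $g_{k,\lambda}h_1\ne0$, fix a point $z_{k,\lambda}$ at which this function does not vanish. The \emph{interior chart} $\lambda$ has the column $(0,g_{k,\lambda}h_1e)$, with $e$ as in \eqref{Eq.e}. Its matrices are $x_i(z_{k,\lambda})$ for $x_i$ and the scalar $\lambda_l$ for $y_l$.
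\end{itemize}
Where $h_1\ne0$ we have $t>1$, and there the $y_l$ are exactly the real and imaginary parts of the entries of $x$. Therefore
\begin{equation}\label{Eq.osc}
\|x_i(z)-x_i(z_{k,\lambda})\|\le4n2^{-k}\quad\text{whenever }(g_{k,\lambda}h_1)(z)\ne0.
\end{equation}

Condition \ref{A1} is clear. Condition \ref{A2} for $y_l$ follows from the support of $g_{k,\lambda}$. For $x_i$ and a collar chart it follows from \eqref{Eq.collar} and \ref{A2} for $D'$. For $x_i$ and an interior chart it follows from \eqref{Eq.e} and \eqref{Eq.osc}.

To prove \ref{A4}, fix a test tuple $(c^x,c^y)$. If a chart with label $\lambda$ admits $\xi$ as in \ref{A4}, then each $\lambda_l$ is within $K2^{-k}$ of an eigenvalue of $c^y_l$. This leaves a bounded number of possibilities for $\lambda$. For a collar chart, \ref{A4} for $D'$, applied to $c^x$, also bounds the number of possibilities for $\mu$.

Finally we prove \ref{A3}. Consider two charts with labels $\lambda$ and $\lambda'$, at levels $k$ and $k'$ with $|k-k'|\le1$, whose columns $v$ and $v'$ satisfy $vv'^*\ne0$. Then $g_{k,\lambda}g_{k',\lambda'}\ne0$, so either label determines the other up to a bounded number of possibilities. If both are collar charts, indexed by $\mu$ and $\mu'$, then also $v_\mu v_{\mu'}^*\ne0$, and \ref{A3} for $D'$ applies.

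It remains to fix an interior chart $\lambda$ and bound the number of $\mu\in I'_{k'}$ that occur in the collar charts meeting it. For each such $\mu$ there is a point $z$ with $t(z)<2$, $(g_{k,\lambda}h_1)(z)\ne0$, and $\phi_z(v_\mu)\ne0$. The column $\phi_z(v_\mu)$ has $m_\mu$ entries, each an $n\times n$ matrix. For $l\le n$ collect the $l$-th rows of these entries into a matrix in $M_{m_\mu,n}$. One of these $n$ matrices, call it $\xi$, has norm at least $n^{-1/2}\|\phi_z(v_\mu)\|$. By \eqref{Eq.collar} and \ref{A2} for $D'$,
\[
\|\xi x_i(z)-c_{\mu,i}\xi\|\le n^{1/2}L2^{-k'}\|\xi\|.
\]
By \eqref{Eq.osc}, the same holds with $x_i(z_{k,\lambda})$ in place of $x_i(z)$ and with a larger constant. So \ref{A4} for $D'$, applied to the single tuple $x(z_{k,\lambda})$, gives the required bound.
\end{proof}

\section{Convergence up to unitary equivalence}\label{S.Conv}

\begin{theorem}\label{T.conv}
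Suppose that a tuple $x$ in a unital \cstar-algebra $D$ has an atlas. Then there is a finite set $\cG$ of moderate maps with the following property.

Let $A$ and $B$ be stable, let $\beta\colon\cM(A)_\infty\to\cM(B)_\infty$ be a $\cG$-isomorphism, and let $\varphi\colon D\to\cM(A)$ be a unital $^*$-homomorphism. For $d\in D$ let $(\psi_j(d))_j$ be a sequence representing $\beta(\varphi(d))$. Then for every $\e>0$ and all sufficiently large $s$ and $s'$ there is a unitary $u\in\cM(B)$ such that
\[
\max_i\|u\psi_{2^s}(x_i)u^*-\psi_{2^{s'}}(x_i)\|<\e.
\]
\end{theorem}

The proof uses the following lemma. It allows us to recover a very small commutator from data that are known only up to a much larger error.

\begin{lemma}\label{L.svd}
Let $c$ and $c'$ be $r$-tuples in $M_m$. There is a basis $(\xi_l)$ of $M_m$, orthonormal for the Hilbert--Schmidt inner product, with the following property. Suppose that $u=\sum_l\xi_l\otimes u_l$ and $u'=\sum_l\xi_l\otimes u'_l$ are matrices over two \cstar-algebras, and $\|u'_l\|\le\|u_l\|$ for all $l$. Then
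\[
\max_i\|c_iu'-u'c'_i\|\le m^2(mr)^{1/2}\max_i\|c_iu-uc'_i\|.
\]
\end{lemma}

\begin{proof}
Define $\Lambda\colon M_m\to M_m^r$ by $\Lambda\xi=(c_i\xi-\xi c'_i)_i$. Choose the basis so that the vectors $\Lambda\xi_l$ are orthogonal, and let $\sigma_l$ be their Hilbert--Schmidt norms. Let $\eta=\max_i\|c_iu-uc'_i\|$. If $\sigma_l\neq0$, then the inner product with $\Lambda\xi_l/\sigma_l$ is a functional on $M_m^r$ of norm at most $(mr)^{1/2}$ with respect to the operator norm. Applying it to $(\Lambda\otimes\id)(u)$ gives $\sigma_l\|u_l\|\le(mr)^{1/2}\eta$. Now use $\|c_iu'-u'c'_i\|\le\sum_l\sigma_l\|u'_l\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.conv}]
Constants implicit in $O(\cdot)$ depend only on the atlas. Pad the charts with zeros so that all $m_\mu$ are equal to one number $m$. This preserves \ref{A1}--\ref{A3}, and \ref{A4} is no longer needed. Let $V_k$ be the column obtained by stacking the $v_\mu$, for $\mu\in I_k$, and let $c_{k,i}=\bigoplus_{\mu\in I_k}c_{\mu,i}$. By \ref{A1} and \ref{A2},
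\begin{equation}\label{Eq.V}
V_k^*V_k=1,\qquad\|V_kx_i-c_{k,i}\cdot V_k\|\le L2^{-k}.
\end{equation}
Call $\mu$ and $\nu$ \emph{adjacent} if their levels differ by at most one and $v_\mu v_\nu^*\ne0$.

\smallskip\noindent\emph{The choice of $\cG$.}
Enumerate $\bigcup_kI_k$ by $\mu\mapsto\#\mu\in\{0,1,2,\dots\}$, in order of increasing level. By \ref{A1} there is a power $P\ge2$ of $2$ such that $|I_0|+\dots+|I_s|\le P^s$ for all $s\ge1$. For $s\ge1$ and $\mu$ of level at most $s$ let
\[
n(s,\mu)=P^s+\#\mu.
\]
These numbers are distinct, and $P^s\le n(s,\mu)<2P^s$.

Define a graph on $\bbN$ as follows. Join $n(s,\mu)$ to $n(s+1,\mu)$, and join it to $n(s,\nu)$ when $\nu\ne\mu$ is adjacent to $\mu$. By \ref{A3} this graph has bounded degree, so its edges can be partitioned into finitely many matchings. Each matching defines an involution of $\bbN$ that fixes the unmatched vertices. It is moderate, because the ratio of the endpoints of an edge is at most $2P$. Let $\cG$ consist of these involutions and the maps $j\mapsto j+1$ and $j\mapsto2j$.

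Fix $\beta$ and $\varphi$. Define a bounded sequence of columns by $a_{n(s,\mu)}=\varphi(v_\mu)$, and $a_j=0$ for all other $j$. Let $b$ be a bounded sequence representing $\beta(a)$.

Fix $N$. By a \emph{local expression at $j$} we mean a linear combination of at most $N$ words of length at most $N$, with coefficients of modulus at most $N$. The letters are the entries of $a_n$ and their adjoints, for $n$ within graph distance $N$ of $j$. Such an expression $W$ has a value $W(a)$, and a value $W(b)$ obtained by substituting $b$ for $a$.

\begin{claim}\label{C.local}
We have $\|W(b)\|-\|W(a)\|\to0$ as $j\to\infty$, uniformly over the local expressions $W$ at $j$.
\end{claim}

\begin{proof}
Choose an arbitrary local expression $W_j$ at each $j$. The sequence $(W_j(a))_j$ is a finite sum of products of bounded scalar sequences and of entries of the sequences $g^*a$ and their adjoints. Here $g$ ranges over compositions of at most $N$ of the involutions in $\cG$. Therefore $\beta$ sends its class to the class of $(W_j(b))_j$. Since $\beta$ is isometric and fixes the characteristic function of every infinite $X\subseteq\bbN$,
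\[
\limsup_{j\in X}\|W_j(b)\|=\limsup_{j\in X}\|W_j(a)\|.
\]
As $X$ and the $W_j$ were arbitrary, the claim follows.
\end{proof}

\noindent\emph{Transporting the matrices $V_kV_l^*$.}
For $k,l\le s$ with $|k-l|\le1$, let $\widehat Q^s_{kl}$ be the $I_k\times I_l$ block matrix whose $(\mu,\nu)$ block is $b_{n(s,\mu)}b_{n(s,\nu)}^*$ if $\mu$ and $\nu$ are adjacent, and $0$ otherwise. With $a$ in place of $b$, this formula gives $\varphi(V_kV_l^*)$.

If a block matrix has at most $N$ nonzero blocks in each row and each column, then its norm is at most $N$ times the largest norm of a block. By \ref{A3} this applies, with one fixed $N$, to all matrices estimated in the next claim.

\begin{claim}\label{C.Q}
There are matrices $Q^s_{kl}=(Q^s_{lk})^*$ over $\cM(B)$ and numbers $\e_s\to0$ such that the following hold whenever $k,l,k'\le s$ pairwise differ by at most one.
\begin{enumerate}
\item\label{Q0} $\|Q^s_{kl}-\widehat Q^s_{kl}\|\le\e_s$.
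\item\label{Q1} $\|Q^s_{kl}Q^s_{lk'}-Q^s_{kk'}\|\le\e_s$ and $\|Q^{s+1}_{kl}-Q^s_{kl}\|\le\e_s$.
\item\label{Q2} $\|c_{k,i}Q^s_{kl}-Q^s_{kl}c_{l,i}\|=O(2^{-k})$ for all $i$.
\end{enumerate}
\end{claim}

\begin{proof}
The entries of $\widehat Q^s_{kl}\widehat Q^s_{lk'}-\widehat Q^s_{kk'}$ and of $\widehat Q^{s+1}_{kl}-\widehat Q^s_{kl}$ are values $W(b)$ of local expressions. In each case $W(a)=0$, by \eqref{Eq.V}. By Claim~\ref{C.local}, the matrices $\widehat Q^s_{kl}$ satisfy \eqref{Q1} for some $\e_s\to0$. They are uniformly bounded, so it suffices to arrange \eqref{Q0} and \eqref{Q2} and then enlarge $\e_s$.

Suppose that $\mu\in I_k$ and $\nu\in I_l$ are adjacent. Since $x_i$ and $c_{\nu,i}$ are self-adjoint,
\[
c_{\mu,i}v_\mu v_\nu^*-v_\mu v_\nu^*c_{\nu,i}=v_\mu\Delta_{\nu,i}^*-\Delta_{\mu,i}v_\nu^*,
\]
and this has norm $O(2^{-k})$. Take the basis $(\xi_h)$ that Lemma~\ref{L.svd} provides for $c_\mu$ and $c_\nu$, and write
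\[
\varphi(v_\mu v_\nu^*)=\sum_h\xi_h\otimes u_h,\qquad b_{n(s,\mu)}b_{n(s,\nu)}^*=\sum_h\xi_h\otimes\widehat u_h.
\]
The coefficients $u_h$ and $\widehat u_h$ are the two values of one local expression. By Claim~\ref{C.local}, $\|\widehat u_h\|\le\|u_h\|+o(1)$ as $s\to\infty$, uniformly in $\mu$, $\nu$, and $h$.

Whenever $\|\widehat u_h\|>\|u_h\|$, rescale $\widehat u_h$ to have norm $\|u_h\|$. This changes each block by $o(1)$, which gives \eqref{Q0}. By Lemma~\ref{L.svd} the new blocks give \eqref{Q2}. Do this for $k\le l$. Then let $Q^s_{lk}=(Q^s_{kl})^*$ for $k<l$, and replace $Q^s_{kk}$ with its real part. These operations preserve \eqref{Q0} and \eqref{Q2}.
\end{proof}

The point of Claim~\ref{C.Q} is that $\e_s$, over which we have no control, does not appear in \eqref{Q2}.

\smallskip\noindent\emph{Connecting $s$ to $s'$.}
For large $s$ and every $k\le s$, the spectrum of $Q^s_{kk}$ lies within $1/4$ of $\{0,1\}$. Let $p^s_k$ be its spectral projection for $[1/2,\infty)$. Then $\|p^s_k-Q^s_{kk}\|\to0$ as $s\to\infty$, uniformly in $k$. By \eqref{Q2} and Cauchy's integral formula on the circle $|\zeta-1|=1/2$,
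\[
\|c_{k,i}p^s_k-p^s_kc_{k,i}\|=O(2^{-k}).
\]

We consider two kinds of \emph{moves} between pairs $(k,s)$ with $k\le s$. To the move from $(k,s)$ to $(k+1,s)$ associate $Y=p^s_{k+1}Q^s_{k+1,k}p^s_k$. To the move from $(k,s)$ to $(k,s+1)$ associate $Y=p^{s+1}_kp^s_k$. In either case write $p$ and $c_i$ for the projection and the matrices at the initial pair, and $p'$ and $c'_i$ for those at the final pair. Then $\|c'_iY-Yc_i\|=O(2^{-k})$.

By \eqref{Q1} there is $s_0$ such that for $s\ge s_0$ every move satisfies $\|Y^*Y-p\|\le1/2$ and $\|YY^*-p'\|\le1/2$. Therefore
\[
T=Y\bigl(1-(p-Y^*Y)\bigr)^{-1/2}
\]
is a partial isometry with $T^*T=p$ and $TT^*=p'$. Expanding $(1-\zeta)^{-1/2}$ in a power series shows that $\|c'_iT-Tc_i\|=O(2^{-k})$. The adjoint $T^*$ implements the reverse move, with the same estimate.

Suppose that $\max(k,s_0)\le s<s'$. Connect $(k,s)$ to $(k,s')$ by the following three sequences of moves:
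\begin{gather*}
(k,s),\ (k+1,s),\ \dots,\ (s,s);\\
(s,s),\ (s,s+1),\ (s+1,s+1),\ \dots,\ (s',s');\\
(s',s'),\ (s'-1,s'),\ \dots,\ (k,s').
\end{gather*}
Each $l\ge k$ is the smaller of the two levels in at most three of these moves. The product $T_{s,s'}$ of the corresponding partial isometries has initial projection $p^s_k$ and final projection $p^{s'}_k$. By the Leibniz rule,
\begin{equation}\label{Eq.sum}
\|c_{k,i}T_{s,s'}-T_{s,s'}c_{k,i}\|\le\sum_{l\ge k}O(2^{-l})=O(2^{-k}),
\end{equation}
uniformly in $s$ and $s'$.

\smallskip\noindent\emph{Conclusion.}
Fix $k$ and let $s\to\infty$. For fixed $\mu$ we have $a_{P^s+\#\mu}=\varphi(v_\mu)$ for all large $s$. Since $\beta$ commutes with the shift and fixes the characteristic function of $\{P^s:s\in\bbN\}$, it follows that $b_{n(s,\mu)}-\psi_{P^s}(v_\mu)\to0$. By \eqref{Eq.V} and \eqref{Q0}, the column $X_s=\psi_{P^s}(V_k)$ therefore satisfies
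\begin{gather*}
X_s^*X_s\to1,\qquad X_sX_s^*-p^s_k\to0,\\
\limsup_s\|X_s\psi_{P^s}(x_i)-c_{k,i}\cdot X_s\|\le L2^{-k}.
\end{gather*}
Hence $X_{s'}^*T_{s,s'}X_s$ is within $o(1)$ of a unitary $u\in\cM(B)$, uniformly in $s'>s$. Together with \eqref{Eq.sum} this gives
\[
\|u\psi_{P^s}(x_i)-\psi_{P^{s'}}(x_i)u\|=O(2^{-k})+o(1).
\]
Since $k$ was arbitrary, this proves the assertion for the powers of $P$. Finally, $\psi_{2j}(x_i)-\psi_j(x_i)\to0$ because $j\mapsto2j$ belongs to $\cG$. As $P$ is a power of $2$, the assertion follows for all powers of $2$.
\end{proof}

\section{Applications}\label{S.App}

A $\cG$-isomorphism $\beta$ fixes the characteristic function of $\{2^s:s\in\bbN\}$. Restricting to these coordinates and indexing them by $s$, we obtain an isomorphism
\[
\beta_0\colon\cM(A)_\infty\to\cM(B)_\infty
\]
that maps $A_\infty$ onto $B_\infty$. The last step of the next proof is the intertwining argument of \cite[\S4]{Gab2}.

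\begin{proposition}\label{P.constant}
For every separable, locally subhomogeneous $D$ there is a countable set $\cG_D$ of moderate maps with the following property. Suppose that $A$ and $B$ are stable, $\beta\colon\cM(A)_\infty\to\cM(B)_\infty$ is a $\cG_D$-isomorphism, and $\varphi\colon D\to A$ is a $^*$-homomorphism. Then there are a $^*$-homomorphism $\varphi'\colon D\to B$ and a unitary $w\in\cM(B)_\infty$ such that
\[
\beta_0\circ\varphi=\Ad w\circ\varphi'.
\]
\end{proposition}

\begin{proof}
Let $D^+$ be obtained by adjoining a unit to $D$. By Theorem~\ref{T.ENST} and Proposition~\ref{P.atlas}, there are countably many tuples in $D^+$, each with an atlas, such that every finite set of self-adjoint elements can be approximated arbitrarily well by terms of a single tuple. Let $\cG_D$ be the union of the sets provided for these tuples by Theorem~\ref{T.conv}.

For $d\in D$ let $(\theta_s(d))_s$ be a sequence in $B$ representing $\beta_0(\varphi(d))$. Choose increasing finite sets $F_n\subseteq D$ with dense union. Apply Theorem~\ref{T.conv} to the unital extension of $\varphi$, and use the fact that $\beta_0\circ\varphi$ is contractive. We obtain $s_1<s_2<\cdots$ such that, for all $s,s'\ge s_n$, the maps $\theta_s$ and $\theta_{s'}$ are unitarily conjugate on $F_n$ up to an error less than $2^{-n}$.

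Let $w_s=1$ for $s\le s_1$. Recursively choose unitaries $w_s\in\cM(B)$ such that
\[
\|w_s^*\theta_s(d)w_s-w_{s_n}^*\theta_{s_n}(d)w_{s_n}\|<2^{-n}\quad\text{for }d\in F_n\text{ and }s_n<s\le s_{n+1}.
\]
Then $w_s^*\theta_s(d)w_s$ converges in $B$ for every $d\in\bigcup_nF_n$. So with $w=(w_s)$, the $^*$-homomorphism $\varphi'=\Ad w^*\circ\beta_0\circ\varphi$ takes values in $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.A}]
An isomorphism between the stabilizations induces an isomorphism between their coronas. For the converse we may assume that $A$ and $B$ are stable. By Theorem~\ref{T.B} there is a $(\cG_A\cup\cG_B)$-isomorphism $\beta$. Apply Proposition~\ref{P.constant} to $\beta$ and $\id_A$, and to $\beta^{-1}$ and $\id_B$. This gives $^*$-homomorphisms $\theta\colon A\to B$ and $\theta'\colon B\to A$, and unitaries $w$ and $w'$, such that
\[
\beta_0|_A=\Ad w\circ\theta,\qquad\beta_0^{-1}|_B=\Ad w'\circ\theta'.
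\]
Applying $\beta_0^{-1}$ to the first equation, we get
\[
\id_A=\Ad\bigl(\beta_0^{-1}(w)w'\bigr)\circ\theta'\circ\theta.
\]
Thus $\theta'\circ\theta$ is approximately unitarily equivalent to $\id_A$. By symmetry, $\theta\circ\theta'$ is approximately unitarily equivalent to $\id_B$. Separable \cstar-algebras that admit such a pair of maps are isomorphic, by Elliott's intertwining theorem (\cite[Corollary~2.3.4]{Ror}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.C}]
We may again assume that $A$ and $B$ are stable.

\eqref{C1} Fix a $\cG_D$-isomorphism $\beta$. The assignment $\varphi\mapsto\varphi'$ of Proposition~\ref{P.constant} preserves kernels. It is well-defined on approximate unitary equivalence classes, since this equivalence is conjugacy by a unitary in the sequence algebra. The assignment associated with $\beta^{-1}$ is its inverse.

\eqref{C2} Take $D=C_0((0,1])$. For every positive contraction $a\in A$ we obtain a positive contraction $a'\in B$ that is unitarily conjugate to $\beta_0(a)$. For elements of $A$, Cuntz subequivalence in $A$ agrees with Cuntz subequivalence in $A_\infty$, and the same holds for $B$. Hence $[a]\mapsto[a']$ is an order embedding of $\Cu(A)$ into $\Cu(B)$. It is onto by symmetry. It is additive because $\beta_0$ preserves orthogonal sums.

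\eqref{C3} The isomorphism $\beta$ of Theorem~\ref{T.B} fixes the characteristic function of every subset of $\bbN$. For every nonprincipal ultrafilter $\mathcal U$ on $\bbN$, it therefore induces an isomorphism of the ultrapowers $\cM(A)_{\mathcal U}\to\cM(B)_{\mathcal U}$ that maps $A_{\mathcal U}$ onto $B_{\mathcal U}$. Now apply \L o\'s's Theorem.
\end{proof}

\section{Concluding remarks}\label{S.Concl}

By Theorem~\ref{T.C}\eqref{C3}, every axiomatizable property of a separable, stable \cstar-algebra is an invariant of its corona. Absorption of a given strongly self-absorbing \cstar-algebra is such a property (see \cite{FS}). So the nonisomorphism theorems for stable coronas in \cite{Far} and \cite{FS}, mentioned in the introduction, are special cases.

Suppose that only $A$ is assumed to be locally subhomogeneous, and that $B$ is a separable algebra with an isomorphic stable corona. Theorem~\ref{T.C}\eqref{C1} then gives an embedding of $A\otimes\cK$ into $B\otimes\cK$. We have not shown that the two algebras are isomorphic in this case.

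Subhomogeneity is used only through the existence of atlases, and the proof needs three of their features. The charts have bounded size, so that Lemma~\ref{L.svd} applies with a uniform constant. Each chart has boundedly many neighbours, so that entrywise estimates give norm estimates. The number of charts grows at most exponentially with the level, so that there are enough coordinates to hold them. Completely positive approximations of a general nuclear \cstar-algebra need not have these features, and the following is left open.

\begin{conjecture}
Separable, nuclear \cstar-algebras with isomorphic stable coronas are stably isomorphic.
\end{conjecture}

Finally, our results do not say that a given isomorphism of coronas is trivial, and by \cite{PW} this cannot be proved in ZFC. They also do not decide the question, raised in \cite{Far}, whether every automorphism of the Calkin algebra is implemented by a unitary on each separable subalgebra.

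\end{document}
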